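\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\STAB}{\mathrm{STAB}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}

\title{One linear program for perfect graphs\\ and graphs of small width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yannakakis proved that the independent set polytope of every graph has a linear relaxation of quasi-polynomial size that implies all clique inequalities. We construct a relaxation of quasi-polynomial size that implies every valid inequality whose support induces a graph with no $t$-vertex path, or a graph of polylogarithmic sim-width. Nothing is assumed about the ambient graph. It follows that one linear program finds a maximum weight independent set in quasi-polynomial time in perfect graphs, $h$-perfect graphs, $P_t$-free graphs, even-hole-free graphs and graphs of small sim-width. The same program works in all graphs obtained from these by repeated gluing along cliques and even sets, and it is given no decomposition. Superpolynomial size is necessary, and the dependence on sim-width is optimal up to polylogarithmic factors in the exponent.
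\end{abstract}

\section{Introduction}\label{sec:intro}

We consider finite simple graphs, and by a \emph{path} we always mean an induced path. A graph is \emph{$P_t$-free} if it has no path with $t$ vertices. A \emph{hole} is an induced cycle with at least four vertices. The \textsc{Maximum Weight Independent Set} problem (MWIS) asks for a heaviest set of pairwise non-adjacent vertices in a vertex-weighted graph. Equivalently, it asks to maximize a linear function over $\STAB(G)$, the convex hull of the incidence vectors of the independent sets of $G$. The \emph{support} of an inequality $\sum_v w_vx_v\le\beta$ is the subgraph induced by the vertices $v$ with $w_v\ne0$.

Much of the work on MWIS in hereditary classes follows one of two approaches. The first is convex. A graph $G$ is perfect exactly when $\STAB(G)$ is defined by non-negativity and the inequalities $\sum_{v\in K}x_v\le1$ for cliques $K$ \cite{Chvatal}. Gr\"otschel, Lov\'asz and Schrijver \cite{GLS} solved MWIS in perfect graphs by semidefinite programming; see \cite{AKT} for a recent algorithm for the unweighted problem based on counting walks. Yannakakis showed that linear programming suffices if quasi-polynomial size is allowed. An \emph{extended formulation} of a polytope is a linear system whose solution set projects onto that polytope.

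\begin{theorem}[\cite{Yannakakis}]\label{thm:Y}
For every $n$-vertex graph $G$, there is a polytope containing $\STAB(G)$ that satisfies all clique inequalities and has an extended formulation of size $n^{\mathcal O(\log n)}$.
\end{theorem}

The second approach is to branch until the graph falls into small pieces. It gives quasi-polynomial algorithms for $P_t$-free graphs \cite{GL,PPR} and for graphs of bounded sim-width \cite{BKR}. Separators also underlie the quasi-polynomial algorithm for even-hole-free graphs \cite{CGHLS}, in which the unweighted problem was recently shown to be polynomial \cite{Hoang}. These arguments do not extend to perfect graphs, which include bipartite expanders. In turn, the clique inequalities are insufficient as soon as the graph has an odd hole.

Abrishami, Chudnovsky, Dibek and Vu\v{s}kovi\'c \cite{ACDV} combined the two approaches. An \emph{even set} is an independent set in which every path between two members has even length. They showed that optimizing over a separator made of few even sets is a submodular problem. This gave a combinatorial algorithm for MWIS in perfect graphs of bounded degree with no prism and no hole of length four. Their algorithm has to find its separators.

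We combine the two approaches in a different way. Separators appear only in the proof, where they are applied to the support of a single inequality. The graph itself need not have any useful separator. The linear program is written down once and serves all supports at the same time.

To state the result we need a width parameter. Let $t\ge2$, and let $(X,Y)$ be a partition of the vertex set of a graph $H$. A set of vertices is \emph{crossing} if it meets both $X$ and $Y$. The \emph{$t$-order} of $(X,Y)$ is the largest number of crossing $t$-vertex paths that are pairwise disjoint and have no edges between them. Take a tree of maximum degree at most three whose leaves are the vertices of $H$. Each edge of the tree defines a partition of $V(H)$. The \emph{$t$-width} of $H$ is the least $k$ for which the tree can be chosen so that all these partitions have $t$-order at most $k$. Graphs with at most one vertex have $t$-width zero.

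The $2$-width is the \emph{sim-width} of \cite{KKST}. For larger $t$, the parameter is a branch decomposition version of induced packing treewidth \cite{NR}. Branching algorithms for graphs with bounded width of this kind appear in \cite{IPT4}. The following graphs have small $t$-width.
\begin{itemize}
\itemsep0em
\item A $P_t$-free graph has $t$-width zero.
\item The $t$-width is at most the sim-width, since a crossing path contains a crossing edge.
\item The sim-width is at most the independence number. Thus cliques have sim-width at most one, and complements of holes have sim-width at most two. Holes also have sim-width at most two.
\item The sim-width is at most the tree-independence number \cite{BKR}. Hence $n$-vertex even-hole-free graphs have sim-width $\mathcal O(\log^{10}n)$ by \cite{CGHLS}.
\end{itemize}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $t\ge2$ and $k\ge0$ be integers, and let $G$ be any graph with $n\ge2$ vertices. There is a polytope $R_{t,k}(G)\supseteq\STAB(G)$ that satisfies every inequality valid for $\STAB(G)$ whose support has $t$-width at most $k$. An extended formulation of $R_{t,k}(G)$, with coefficients in $\{0,1,-1\}$, can be constructed from $G$, $t$ and $k$ in time
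\[
n^{\mathcal O(t^2(k+t\log n)\log^2n)}.
\]
\end{theorem}

There is no restriction on the coefficients of the inequalities or on the number of vertices in their supports. The closest earlier statements that we know are Theorem~\ref{thm:Y}, made constructive in \cite{AF}, and the theorem of Bienstock and Ozbay \cite{BO} that the Sherali--Adams hierarchy implies the valid inequalities whose supports have small treewidth. Supports of both kinds have small sim-width.

Call a graph $G$ \emph{$(t,k)$-perfect} if the support of every facet-defining inequality of $\STAB(G)$ has $t$-width at most $k$. Perfect graphs are $(2,1)$-perfect. The $h$-perfect graphs, in which odd hole inequalities are also allowed as facets, are $(2,2)$-perfect. Every graph of $t$-width at most $k$ is $(t,k)$-perfect, since taking induced subgraphs does not increase the $t$-width.

\begin{theorem}\label{thm:algorithm}
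MWIS with non-negative rational weights can be solved in $n$-vertex $(t,k)$-perfect graphs in time $n^{\mathcal O(t^2(k+t\log n)\log^2n)}$ times a polynomial in the encoding length of the weights. The input consists only of the graph, the weights, $t$ and $k$.
\end{theorem}

The even sets of \cite{ACDV} give a way to build further $(t,k)$-perfect graphs. We say that $G$ is obtained by \emph{gluing} two induced subgraphs $G_1$ and $G_2$ \emph{along} $Z$ if every vertex and edge of $G$ belongs to $G_1$ or $G_2$, and $V(G_1)\cap V(G_2)=Z$.

\begin{theorem}\label{thm:gluing}
Let $G$ be obtained by gluing two $(t,k)$-perfect graphs along a set that is a clique, or is an even set in each of them. Then $G$ is $(t,k)$-perfect.
\end{theorem}

The gluing may be repeated any number of times, along sets of any size, without changing $t$ or $k$. The resulting graphs need be neither perfect nor of small width.

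The size in Theorem~\ref{thm:main} cannot be made polynomial, even for $(t,k)=(2,1)$. Indeed, the lower bound of G\"o\"os \cite{Goos} for the clique versus independent set problem shows that superpolynomial size is needed already in Theorem~\ref{thm:Y}. Moreover, $R_{2,n}(G)=\STAB(G)$, and there are graphs for which $\STAB(G)$ has no extended formulation of size $2^{o(n/\log n)}$ \cite{GJW}. So the linear dependence of the exponent on $k$ is best possible up to factors polylogarithmic in $n$.

We should also say what is not achieved here. The algorithm uses linear programming and takes quasi-polynomial time, so it is not the combinatorial polynomial-time algorithm for perfect graphs that motivates \cite{ACDV}. We do not decide whether perfect graphs have extended formulations of polynomial size. Nor do we determine the complexity of MWIS in graphs with no odd hole.

The difficulty in Theorem~\ref{thm:main} is the following. A branching algorithm on a support $H$ repeatedly asks for the first vertex of the solution in a list of vertices that depends on $H$. There are exponentially many supports, and a small linear program cannot contain all these questions. We show that they can be replaced by questions that depend only on $G$ and on a few named vertices. The mechanism is the distinction between high and low degree in Yannakakis' protocol, applied to a family of small sets in place of the vertex set.

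Section~\ref{sec:program} defines the linear program. Section~\ref{sec:clearing} proves the main lemma, which shows that the permitted questions suffice to destroy a prescribed family of small sets. Section~\ref{sec:splitting} uses that lemma to split graphs of small $t$-width. Section~\ref{sec:even} proves Theorem~\ref{thm:gluing}, and Section~\ref{sec:last} proves Theorems~\ref{thm:main} and~\ref{thm:algorithm}.

\paragraph{Definitions and notation.}
For a set $D$ of vertices, $N[D]$ consists of $D$ and all neighbors of vertices of $D$. We say that $D$ \emph{touches} a set $T$ if $T\cap N[D]\neq\emptyset$, and that a vertex $v$ touches $T$ if $\{v\}$ does. Two disjoint sets are \emph{anticomplete} if no edge joins them. We identify paths and components with their vertex sets. The incidence vector of $S$ is $\chi^S$. For $w\in\mathbb R^{V(G)}$ and $A\subseteq V(G)$, let $\alpha_w(A)$ be the maximum weight of an independent subset of $A$, the empty set being allowed.

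\section{Queries and the linear program}\label{sec:program}

\noindent\textbf{Standing assumptions for Sections \ref{sec:program}--\ref{sec:splitting} and \ref{sec:last}:} \emph{$G$ is a graph with vertex set $V$, where $|V|=n\ge2$, and $V$ has a fixed linear order. The numbers $t\ge2$ and $k\ge0$ are integers, and}
\[
\ell=\lceil\log_2n\rceil,\qquad L=t\ell+1,\qquad d=t(k+72L),\qquad b=64\,dt\ell^2 .
\]

Let $\U_0$ be the family of all non-empty subsets of $V$ with at most $t$ elements, so $|\U_0|\le n^t$. A \emph{state} is a triple $(I,U,\U)$, where $I$ is an independent set, $U\subseteq V\setminus N[I]$, and $\U\subseteq\U_0$. An independent set $S$ \emph{fits} the state if $I\subseteq S\subseteq I\cup U$. Thus $I$ is the set of vertices known to lie in $S$, and $U$ is the set of undecided vertices. The family $\U$ serves only to decide which question is asked next. A vertex of $U$ is \emph{heavy} if it touches more than $|\U|/(2d)$ members of $\U$.

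There are three kinds of \emph{moves} at a state $(I,U,\U)$. Each move has a cost and a list of outcomes.

\begin{itemize}
\item The \emph{reset} costs $1$. Its only outcome is $(I,U,\U_0)$.
\item For each $D\subseteq V$ with $1\le|D|\le d$, the \emph{restriction to $D$} costs $|D|$. Its only outcome is
\[
(I,\ U,\ \{T\in\U: D\text{ touches }T\}).
\]
\item The \emph{query} costs $1$. Let $y_1,\dots,y_m$ be the heavy vertices in order, where possibly $m=0$. For each $i\in\{1,\dots,m\}$ there is a \emph{positive} outcome
\[
\bigl(I\cup\{y_i\},\ \ U\setminus(\{y_1,\dots,y_{i-1}\}\cup N[\{y_i\}]),\ \ \{T\in\U:y_i\text{ does not touch }T\}\bigr).
\]
There is also one \emph{negative} outcome, $(I,\ U\setminus\{y_1,\dots,y_m\},\ \U)$.
\end{itemize}

The query asks for the first heavy vertex of $S$, if there is one. Hence every move has the following property.
\begin{equation}\label{eq:partition}
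\parbox{0.85\textwidth}{\emph{An independent set that fits a state fits exactly one outcome of the move. An independent set that does not fit the state fits no outcome.}}
\end{equation}

Let $\T$ be the rooted tree of all sequences of moves and outcomes that start at $(\emptyset,V,\U_0)$ and have total cost at most $b$. A node $\tau$ has a state $(I_\tau,U_\tau,\U_\tau)$ and a total cost $c(\tau)$. A move is \emph{available} at $\tau$ if its cost is at most $b-c(\tau)$. The children of $\tau$ correspond to the outcomes of all moves available at $\tau$. Different nodes may have the same state.

The linear program has a variable $\lambda_\tau\in\mathbb R$ and a vector of variables $x^\tau\in\mathbb R^V$ for each node $\tau$. In the manner of disjunctive programming \cite{Balas}, $\lambda_\tau$ stands for the probability that a random independent set fits $\tau$. Likewise $x^\tau_v$ stands for the probability that it fits $\tau$ and contains $v$. The constraints are as follows.

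\begin{enumerate}[(P1)]
\itemsep0em
\item $\lambda_\tau=1$ when $\tau$ is the root, and $\lambda_\tau\ge0$ for all $\tau$.
\item For every node $\tau$, we have $x^\tau_v=\lambda_\tau$ for $v\in I_\tau$, $\ 0\le x^\tau_v\le\lambda_\tau$ for $v\in U_\tau$, and $x^\tau_v=0$ for all other $v$.
\item For every node $\tau$ and every move available at $\tau$, we have $\lambda_\tau=\sum_\rho\lambda_\rho$ and $x^\tau=\sum_\rho x^\rho$. Here $\rho$ ranges over the children given by that move.
\end{enumerate}

Let $R_{t,k}(G)$ be the set of values taken by the vector at the root, over all solutions of (P1)--(P3).

\begin{lemma}\label{lemma:size}
The polytope $R_{t,k}(G)$ contains $\STAB(G)$. The system \textup{(P1)--(P3)} can be constructed in time $n^{\mathcal O(b)}$.
\end{lemma}

\begin{proof}
Let $S$ be independent. Set $\lambda_\tau=1$ if $S$ fits the state of $\tau$, and $\lambda_\tau=0$ otherwise. Set $x^\tau=\lambda_\tau\chi^S$. Then (P1) and (P2) hold, and (P3) follows from \eqref{eq:partition}. So $\chi^S\in R_{t,k}(G)$, and the first assertion follows by convexity.

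We encode a node by a word. A reset is one letter. A query together with its outcome is one of $n+1$ letters. A restriction is written by listing the vertices of $D$ and marking the last one, which uses an alphabet of $2n$ further letters. The length of the word is the cost of the node, so $\T$ has at most $(3n+3)^b$ nodes. Each state is computed from the state of its parent in time $n^{\mathcal O(t)}$. Each node and each available move contributes $\mathcal O(n)$ constraints, and there are fewer pairs of a node and an available move than there are nodes. Since $t\le b$, the second assertion follows.
\end{proof}

We say that $A\subseteq V$ is \emph{settled} at a node $\tau$ if, for every solution of (P1)--(P3) and every $w\in\mathbb R^V$,
\[
\sum_{v\in A\cap U_\tau}w_vx^\tau_v\ \le\ \lambda_\tau\,\alpha_w(A\cap U_\tau).
\]
Our aim is to show that every set inducing a graph of $t$-width at most $k$ is settled at the root. The next lemma contains all that we use about the linear program.

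\begin{lemma}\label{lemma:rules}
A set $A\subseteq V$ is settled at $\tau$ in each of the following cases:
\begin{enumerate}[(i)]
\itemsep0em
\item $|A\cap U_\tau|\le1$;
\item every component of $G[A\cap U_\tau]$ is settled at $\tau$;
\item for some move available at $\tau$, the set $A$ is settled at every child given by that move.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (i) follows from $0\le x^\tau_v\le\lambda_\tau$. Case (ii) follows by adding the inequalities for the components, since $\alpha_w$ is additive over components.

For (iii), let $\rho$ be a child given by the move, and put $B=A\cap U_\tau\cap I_\rho$. By (P2) at $\rho$, and since $A$ is settled at $\rho$,
\[
\sum_{v\in A\cap U_\tau}w_vx^\rho_v
=\lambda_\rho\sum_{v\in B}w_v+\sum_{v\in A\cap U_\rho}w_vx_v^\rho
\le\lambda_\rho\Bigl(\sum_{v\in B}w_v+\alpha_w(A\cap U_\rho)\Bigr).
\]
The set $B$ is independent and anticomplete to $U_\rho$. Both $B$ and $A\cap U_\rho$ lie in $A\cap U_\tau$. So the right-hand side is at most $\lambda_\rho\alpha_w(A\cap U_\tau)$. Now sum over $\rho$ and apply (P3).
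\end{proof}

\section{Clearing families of small sets}\label{sec:clearing}

A \emph{strategy} from a state is a finite rooted tree of states, starting at the given one, in which the children of each non-leaf are all the outcomes of a single move. Its \emph{cost} is the largest total cost of the moves on a route from the root to a leaf.

The moves were defined in terms of $G$ alone. The next lemma shows that they can nevertheless be used to destroy a family of small sets chosen afterwards. The only requirement is that what survives of the family can always be touched by a few undecided vertices. We allow a limited number of exceptions, which will be needed for $t>2$.

Let $(\F_j)_{j\in J}$ be finitely many subfamilies of $\U_0$. An index $j$ is \emph{alive} at a state $(I,U,\U)$ if some member of $\F_j$ is a subset of $U$.

\begin{lemma}\label{lemma:clearing}
Let $\sigma$ be a state with set of undecided vertices $U^*$, and let $e\ge0$. Suppose that for every $U\subseteq U^*$ there is a set $D\subseteq U$ with $|D|\le d$ and the following property: for all but at most $e$ indices $j\in J$, the set $D$ touches every member of $\F_j$ that is a subset of $U$. Then there is a strategy from $\sigma$ of cost at most $8dt\ell$ such that at most $Le$ indices are alive at each leaf.
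\end{lemma}

\begin{proof}
Along each route of the strategy we keep a set $J_0\subseteq J$ of \emph{abandoned} indices, initially empty. We begin with a reset. Then we repeat the following round, in which $(I,U,\U)$ always denotes the current state.

\begin{enumerate}[1.]
\itemsep0em
\item If $\U=\emptyset$, stop. Otherwise make the query.
\item If the outcome is positive, the round ends.
\item If the outcome is negative, choose $D$ for the new set $U$ as in the hypothesis, and add the at most $e$ exceptional indices to $J_0$. If $D=\emptyset$, stop. Otherwise make the restriction to $D$.
\end{enumerate}

\begin{equation}\label{eq:invariant}
\parbox{0.85\textwidth}{\emph{At all times after the reset, if $j\notin J_0$ and $T\in\F_j$ is a subset of $U$, then $T\in\U$.}}\tag{3.1.1}
\end{equation}
\emph{Proof of \eqref{eq:invariant}}: This holds just after the reset. Afterwards $U$ only shrinks and $J_0$ only grows, so it is enough to consider the sets that are removed from $\U$. In the positive outcome with vertex $y$, each removed set meets $N[\{y\}]$. It is therefore not a subset of the new set $U$. A negative outcome removes nothing. The restriction to $D$ removes only sets that $D$ does not touch. By the choice of $D$, no such set is both a subset of $U$ and a member of $\F_j$ for an index $j\notin J_0$. This proves \eqref{eq:invariant}.

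\begin{equation}\label{eq:shrink}
\parbox{0.85\textwidth}{\emph{On each route there are at most $2dt\ell+1$ positive outcomes and at most $L$ negative outcomes.}}\tag{3.1.2}
\end{equation}
\emph{Proof of \eqref{eq:shrink}}: After the reset $|\U|\le n^t$, and $\U$ never grows. A query is made only when $|\U|\ge1$. A positive outcome multiplies $|\U|$ by at most $1-1/(2d)$, because its vertex is heavy. So there are at most $2dt\ln n+1\le 2dt\ell+1$ positive outcomes.

A negative outcome removes all heavy vertices from $U$ and leaves $\U$ unchanged. Since $D$ is a subset of the new set $U$, each vertex of $D$ touches at most $|\U|/(2d)$ members of $\U$. Since $|D|\le d$, the restriction to $D$ at least halves $|\U|$. Every negative outcome is followed by such a restriction or by a stop. So there are at most $t\log_2n+1\le L$ negative outcomes. This proves \eqref{eq:shrink}.

\medskip
By \eqref{eq:shrink} the strategy is finite. As $L\le2t\ell$, its cost is at most
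\[
1+(2dt\ell+1)+L(d+1)\le8dt\ell .
\]
At a leaf we have $|J_0|\le Le$. If we stopped because $\U=\emptyset$, then no index outside $J_0$ is alive, by \eqref{eq:invariant}. If we stopped because $D=\emptyset$, then the same holds by the choice of $D$, since the empty set touches nothing.
\end{proof}

\section{Splitting graphs of small $t$-width}\label{sec:splitting}

We apply Lemma~\ref{lemma:clearing} twice to a balanced partition of a support. The first application destroys all long crossing paths. The second destroys all paths between most pairs of vertices on opposite sides. Grouping paths by their ends in this way comes from the branching algorithm of \cite{PPR}. The sets $D$ for the second application are supplied by the path argument of Gy\'arf\'as \cite{Gyarfas}, in the following form.

\begin{lemma}\label{lemma:path}
Let $C$ be a connected graph whose vertex set is partitioned into $X$ and $Y$. Suppose that every crossing path of $C$ has fewer than $t$ vertices. Then there is $D\subseteq V(C)$ with $|D|\le t$ such that every crossing component of $C\setminus N[D]$ has at most $|V(C)|/2$ vertices.
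\end{lemma}

\begin{proof}
We build a path $v_1,v_2,\dots$, starting at any vertex $v_1$. Suppose that $v_1,\dots,v_i$ have been chosen. If $C\setminus N[\{v_1,\dots,v_i\}]$ has no crossing component with more than $|V(C)|/2$ vertices, we stop and take $D=\{v_1,\dots,v_i\}$. Otherwise, let $C_i$ be the unique such component. We claim that there is a vertex $v_{i+1}$ that extends the path and has a neighbor in $C_i$.

For $i=1$, connectivity gives a vertex outside $C_1$ with a neighbor in $C_1$. This vertex lies in $N[\{v_1\}]$ and is different from $v_1$, as required. Let $i\ge2$. Then $C_i\subseteq C_{i-1}$, since both sets contain more than half of the vertices. The inclusion is proper, since $v_i$ has a neighbor in $C_{i-1}$. So some vertex $v_{i+1}\in C_{i-1}\setminus C_i$ has a neighbor in $C_i$. This vertex lies in $N[\{v_1,\dots,v_i\}]$ but not in $N[\{v_1,\dots,v_{i-1}\}]$. The latter set contains $v_i$, so $v_{i+1}$ is a neighbor of $v_i$ that extends the path. This proves the claim.

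Whenever $C_i$ exists, it contains a vertex $u$ on the side of the partition opposite to $v_1$. Append to $v_1,\dots,v_{i+1}$ a shortest path from $v_{i+1}$ to $u$ in $C_i\cup\{v_{i+1}\}$. Since $C_i$ is anticomplete to $\{v_1,\dots,v_i\}$, the result is a crossing path with at least $i+2$ vertices. Hence $i+2<t$, and the construction stops with $|D|\le t$.
\end{proof}

\begin{lemma}\label{lemma:shatter}
Let $a$ and $p$ be positive integers. Let $F$ be a graph with at most $a$ vertices, whose vertex set is partitioned into $X$ and $Y$. Suppose that every crossing path of $F$ has fewer than $t$ vertices. Then there is $D\subseteq V(F)$ with $|D|\le2pt$ such that every crossing component of $F\setminus N[D]$ has at most $a/p$ vertices.
\end{lemma}

\begin{proof}
Start with the collection of components of $F$. As long as the collection has a crossing member $C$ with more than $a/p$ vertices, \emph{process} $C$ as follows. Take the set $D_C$ given by Lemma~\ref{lemma:path} for $F[C]$, and replace $C$ by the components of $F[C\setminus N[D_C]]$. Let $D$ be the union of the sets $D_C$. Every component of $F\setminus N[D]$ is contained in a member of the final collection. So if it is crossing, then it has at most $a/p$ vertices.

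Any two processed sets are either disjoint, or one is contained in the other and has at most half its size. Thus, for each integer $j\ge0$, the processed sets with size in the interval $(2^ja/p,\ 2^{j+1}a/p]$ are pairwise disjoint. There are at most $p/2^j$ of them. So at most $2p$ sets are processed in all, and $|D|\le2pt$.
\end{proof}

\begin{lemma}\label{lemma:split}
Let $H$ be an induced subgraph of $G$ of $t$-width at most $k$, and let $A\subseteq V(H)$ with $|A|\ge2$. From every state there is a strategy of cost at most $16dt\ell$ with the following property. At each leaf $(I,U,\U)$, every component of $G[A\cap U]$ has at most $5|A|/6$ vertices.
\end{lemma}

\begin{proof}
Put $a=|A|$. In a tree of maximum degree at most three with $a\ge2$ marked leaves, some edge has at most $2a/3$ marked leaves on each side. Apply this to a tree witnessing the $t$-width of $H$, with the vertices of $A$ marked. We obtain a partition $(X,Y)$ of $A$ with $|X|,|Y|\le2a/3$ whose $t$-order in $G[A]$ is at most $k$.

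\begin{equation}\label{eq:first}
\parbox{0.85\textwidth}{\emph{From every state there is a strategy of cost at most $8dt\ell$ such that, at each leaf $(I,U,\U)$, every crossing path of $G[A\cap U]$ has fewer than $t$ vertices.}}\tag{4.3.1}
\end{equation}
\emph{Proof of \eqref{eq:first}}: Let $\F$ be the family of crossing $t$-vertex paths of $G[A]$. Given $U\subseteq V$, choose a maximal collection of pairwise anticomplete members of $\F$ contained in $U$, and let $D$ be their union. Then $D\subseteq U$ and $|D|\le kt\le d$. By maximality, $D$ touches every member of $\F$ contained in $U$. Apply Lemma~\ref{lemma:clearing} with the single family $\F$ and with $e=0$. At each leaf, no member of $\F$ is contained in $U$. A crossing path with at least $t$ vertices has an edge between $X$ and $Y$, and so has a crossing subpath with exactly $t$ vertices. This proves \eqref{eq:first}.

\begin{equation}\label{eq:second}
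\parbox{0.85\textwidth}{\emph{From every leaf of the strategy in \eqref{eq:first} there is a strategy of cost at most $8dt\ell$ such that, at each of its leaves $(I,U,\U)$, at most $a^2/36$ pairs in $X\times Y$ lie in a common component of $G[A\cap U]$.}}\tag{4.3.2}
\end{equation}
\emph{Proof of \eqref{eq:second}}: Let $U^*$ be the set of undecided vertices at the given leaf. For $(u,v)\in X\times Y$, let $\F_{uv}$ be the family of paths from $u$ to $v$ in $G[A\cap U^*]$. By \eqref{eq:first}, $\F_{uv}\subseteq\U_0$.

Put $p=36L$. Given $U\subseteq U^*$, apply Lemma~\ref{lemma:shatter} to $F=G[A\cap U]$. It gives $D\subseteq U$ with $|D|\le72Lt\le d$. Suppose that some member of $\F_{uv}$ is contained in $U$ and is not touched by $D$. Then $u$ and $v$ lie in one component of $F\setminus N[D]$. This component is crossing, so it has at most $a/p$ vertices. Hence there are at most $a^2/p$ such pairs $(u,v)$.

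Lemma~\ref{lemma:clearing} therefore applies with $e=a^2/p$. It leaves at most $Le=a^2/36$ pairs alive. A pair is alive exactly when its two vertices lie in a common component of $G[A\cap U]$. This proves \eqref{eq:second}.

\medskip
Follow the strategy of \eqref{eq:first} by the strategies of \eqref{eq:second}. Suppose that at a final leaf some component of $G[A\cap U]$ has more than $5a/6$ vertices. Since $|X|,|Y|\le2a/3$, it has more than $a/6$ vertices in each of $X$ and $Y$. This contradicts \eqref{eq:second}.
\end{proof}

\section{Gluing along cliques and even sets}\label{sec:even}

The next lemma is due to Chv\'atal \cite{Chvatal} in the case of cliques. For even sets it is a polyhedral counterpart of \cite[Lemma~2.2]{ACDV}, and its proof uses the same exchange of components. That exchange also underlies Tucker's work on coloring graphs with an independent cutset \cite{Tucker}.

\begin{lemma}\label{lemma:glue}
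Let $G$ be obtained by gluing $G_1$ and $G_2$ along $Z$, where $Z$ is a clique or is an even set in both $G_1$ and $G_2$. Then $x\in\STAB(G)$ if and only if the restriction of $x$ to $V(G_i)$ belongs to $\STAB(G_i)$ for $i=1,2$.
\end{lemma}

\begin{proof}
Necessity is clear. For sufficiency, let $\mu_i$ be a probability distribution on the independent sets of $G_i$ under which each $v\in V(G_i)$ appears with probability $x_v$. It is enough to choose $\mu_1$ and $\mu_2$ so that the intersection with $Z$ has the same distribution under both. They can then be coupled to agree on $Z$, and the union of the two random sets is an independent set of $G$ with expected incidence vector $x$.

If $Z$ is a clique, the intersection has at most one vertex, so its distribution is determined by $x$. We may therefore assume that $Z$ is an even set in both graphs. By compactness, choose $\mu_i$ to maximize the expectation of $|S\cap Z|^2$.

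\begin{equation}\label{eq:chain}
\parbox{0.85\textwidth}{\emph{If $S$ and $S'$ have positive probability under $\mu_i$, then one of $S\cap Z$ and $S'\cap Z$ contains the other.}}\tag{5.1.1}
\end{equation}
\emph{Proof of \eqref{eq:chain}}: Suppose that $Z_1=(S\setminus S')\cap Z$ and $Z_2=(S'\setminus S)\cap Z$ are both non-empty. The graph $G_i[S\triangle S']$ is bipartite, with sides $S\setminus S'$ and $S'\setminus S$. A path in it from $Z_1$ to $Z_2$ would have odd length. Since $Z$ is an even set, no component meets both $Z_1$ and $Z_2$.

Let $W$ be the union of the components that meet $Z_2$, and put $T=S\triangle W$ and $T'=S'\triangle W$. These sets are independent and satisfy $\chi^T+\chi^{T'}=\chi^S+\chi^{S'}$. Moreover, $T\cap Z=(S\cup S')\cap Z$ and $T'\cap Z=S\cap S'\cap Z$. Hence
\[
|T\cap Z|^2+|T'\cap Z|^2-|S\cap Z|^2-|S'\cap Z|^2=2|Z_1||Z_2|>0 .
\]
Moving the same small amount of probability from $S$ to $T$ and from $S'$ to $T'$ contradicts the choice of $\mu_i$. This proves \eqref{eq:chain}.

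\medskip
A distribution on a chain of subsets of $Z$ is determined by the probabilities $x_v$ of the single vertices. It is the distribution of $\{v\in Z:x_v>\theta\}$, where $\theta$ is uniform in $[0,1]$. So $\mu_1$ and $\mu_2$ induce the same distribution on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Let $G_1$ and $G_2$ be the two graphs. By Lemma~\ref{lemma:glue}, their facet-defining inequalities together define $\STAB(G)$. Since $\STAB(G)$ is full-dimensional, each of its facet-defining inequalities is a positive multiple of one of these. The support of that inequality is the same graph in $G$ as in $G_1$ or $G_2$, so it has $t$-width at most $k$.
\end{proof}

\section{The relaxation and $(t,k)$-perfect graphs}\label{sec:last}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $b=\mathcal O(t^2(k+t\log n)\log^2n)$. So Lemma~\ref{lemma:size} gives the containment $\STAB(G)\subseteq R_{t,k}(G)$ and the running time. Let $\sum_vw_vx_v\le\beta$ be valid for $\STAB(G)$, and suppose that its support $H$ has $t$-width at most $k$.

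\begin{equation}\label{eq:induction}
\parbox{0.85\textwidth}{\emph{Let $r\ge0$ be an integer, let $A\subseteq V(H)$ with $|A|\le(6/5)^r$, and let $\tau$ be a node of $\T$ with $c(\tau)\le b-16dt\ell r$. Then $A$ is settled at $\tau$.}}\tag{6.1}
\end{equation}
\emph{Proof of \eqref{eq:induction}}: We use induction on $r$. If $|A|\le1$, which includes the case $r=0$, apply Lemma~\ref{lemma:rules}(i). Otherwise, follow the strategy of Lemma~\ref{lemma:split} from the state of $\tau$. Its cost is at most $16dt\ell$. Hence all its moves are available, and we may regard it as a subtree of $\T$. Each of its leaves $\rho$ satisfies $c(\rho)\le b-16dt\ell(r-1)$.

Every component of $G[A\cap U_\rho]$ has at most $(6/5)^{r-1}$ vertices, and so is settled at $\rho$ by induction. By Lemma~\ref{lemma:rules}(ii), $A$ is settled at $\rho$. Applying Lemma~\ref{lemma:rules}(iii) from the leaves of the strategy up to its root shows that $A$ is settled at $\tau$. This proves \eqref{eq:induction}.

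\medskip
Take $r=4\ell$. Then $(6/5)^r\ge2^\ell\ge n$ and $16dt\ell r=b$. So \eqref{eq:induction} shows that $V(H)$ is settled at the root of $\T$. At the root we have $\lambda=1$ and $U=V$. Thus every $x\in R_{t,k}(G)$ satisfies
\[
\sum_{v\in V}w_vx_v=\sum_{v\in V(H)}w_vx_v\le\alpha_w(V(H))\le\beta,
\]
where the last inequality holds because $\sum_vw_vx_v\le\beta$ is valid for $\STAB(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Let $G$ be $(t,k)$-perfect. By Theorem~\ref{thm:main}, $R_{t,k}(G)$ contains $\STAB(G)$ and satisfies all its facet-defining inequalities. So the two polytopes are equal. A polynomial-time linear programming algorithm applied to (P1)--(P3) therefore computes $\alpha_w(V)$ within the stated time, for any rational $w$.

To find an optimal set, consider the vertices one at a time. Set the weight of the current vertex to zero if this does not decrease the optimum. At the end the optimum is unchanged. Every vertex that still has positive weight belongs to every optimal independent set for the final weights. These vertices thus form an independent set whose weight is the optimum. In total, $n+1$ linear programs are solved.
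\end{proof}

\end{document}
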